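\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\sz}[1]{\lVert #1\rVert}

\begin{document}

\title{Determining $k$-vertex-connected components in linear time\\ in minor-free graphs and in non-sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of listing the maximal $k$-vertex-connected subgraphs of an undirected graph. For graphs excluding a fixed minor, we solve it deterministically in linear time, for all values of $k$ at once. For arbitrary graphs and any fixed $k$ and $\varepsilon>0$, we solve it in expected time $\Oh(m+n^{1+\varepsilon})$, which is linear whenever $m\ge n^{1+\varepsilon}$.
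\end{abstract}

\section{Introduction}

A graph is \emph{$k$-vertex-connected}, or simply \emph{$k$-connected}, if it has more than $k$ vertices and cannot be disconnected by deleting fewer than $k$ of them. Following Nadara, Radecki, Smulewicz and Sokołowski~\cite{NRSS}, we call the maximal $k$-connected subgraphs of a graph its \emph{$k$-vertex-connected components}. Aho, Hopcroft and Ullman~\cite[Problem 5.30]{AHU} asked in 1974 whether $k$-connected components can be found in linear time for each $k$, without fixing a definition. The case $k=4$ is the first open problem of~\cite{NRSS}.

The known linear time algorithms for $k\ge3$ in general graphs concern a different notion, in which the paths that hold a component together may run outside of it. That notion depends only on the small cuts of the input graph. To find maximal $k$-connected subgraphs, one splits the graph along a small separator and continues with the two sides. The sides may have new small separators, and there may be $\Omega(n)$ such rounds. Below we review the previous work on both notions.

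\paragraph{$\mathbf{k\le2}$.} The two notions agree, and depth-first search finds the components in linear time~\cite{Tarjan}.

\paragraph{$\mathbf{k=3}$.} Hopcroft and Tarjan~\cite{HT} decompose a graph along its separators of size two in linear time. Their parts contain virtual edges and need not be subgraphs. In planar graphs, this decomposition can be maintained under edge deletions in total time $\Oh(n\log^2n)$~\cite{SPQR}, and the maximal $3$-edge-connected subgraphs can be found in linear time~\cite{Contracting}.

\paragraph{$\mathbf{k\ge4}$.} Kanevsky et al.~\cite{Kanevsky} determine pairwise $4$-vertex-connectivity in time $\Oh(m+n\alpha(n))$. Pairwise $k$-edge-connectivity was solved in linear time for $k=4$~\cite{NRSS,GIK}, then for $k=5$~\cite{Kosinas}, and finally for every fixed $k$ by Korhonen~\cite{Korhonen}. Korhonen's algorithm also finds a vertex separator of size less than $k$ in linear time. Calling it after every split gives the $k$-vertex-connected components in time $\Oh(nm)$; an earlier bound for fixed $k$ is $\Oh(n^3)$~\cite{HKL}. For the edge variant, that is, for maximal $k$-edge-connected subgraphs with fixed $k$, Chechik et al.~\cite{Chechik} achieved time $\widetilde{\Oh}(m\sqrt n)$, and Saranurak and Yuan~\cite{SY} achieved $\Oh(m+n^{1+o(1)})$. To our knowledge, no linear time algorithm for maximal $4$-connected subgraphs was known, even in planar graphs.

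\subsection{Our results}

\begin{theorem}\label{thm:minor}
Fix $h$. Given a $K_h$-minor-free graph, its $k$-vertex-connected components and its maximal $k$-edge-connected subgraphs can be computed deterministically, for all $k$, in total time $\Oh(n)$.
\end{theorem}

\begin{theorem}\label{thm:dense}
Fix $k$ and $\varepsilon>0$. There is a Las Vegas algorithm computing the $k$-vertex-connected components of any graph in expected time $\Oh(m+n^{1+\varepsilon})$.
\end{theorem}

Thus, for every $k$, the question has a positive answer in every proper minor-closed class and in all graphs with at least $n^{1+\varepsilon}$ edges. We do not settle it in full: for general sparse graphs our time bound is $\Oh(n^{1+\varepsilon})$.

Both theorems come from one algorithm, which carries out the splitting process on a sequence of rapidly shrinking hypergraphs. The hyperedges of each of them represent well-linked sets of hyperedges of the previous one. The main point is that the number of changes made at a level during the \emph{whole process} shrinks as rapidly as the levels themselves. Hence we can afford ever slower data structures at the higher levels.

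Several ingredients are borrowed. Replacing a well-linked set by a hyperedge goes back to Robertson and Seymour~\cite{RS} and is central to~\cite{Korhonen}. Counting the splits needed to reach well-linked sets is due to Chuzhoy~\cite{Chuzhoy} and Chalermsook et al.~\cite{Chalermsook}, and Jin and Sun~\cite{JS} combined such sparsifiers with expanders and local search. Divisions into regions have been used for dynamic connectivity in~\cite{EGIS,LS,HR}. The sampling step of Theorem~\ref{thm:dense} follows Karger, Klein and Tarjan~\cite{KKT}.

\subsection{Organization of the work}

Section~\ref{sec:division} reduces Theorem~\ref{thm:minor} to a statement about graphs given with a hierarchy of regions. Section~\ref{sec:expander} provides a data structure that finds sparse separations in a changing hypergraph. The main algorithm is described and proved correct in Section~\ref{sec:algorithm}, and its running time is analyzed in Section~\ref{sec:time}. Theorem~\ref{thm:dense} is proved in Section~\ref{sec:dense}. Section~\ref{sec:open} lists open problems.

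\section{Preliminaries}

We work in the word RAM model. Logarithms are binary, and $x^+=\max(x,0)$. Input graphs are simple and have no isolated vertices.

\paragraph{Hypergraphs.} A hypergraph $H$ is a finite family of nonempty vertex sets, possibly with repetitions. An \emph{incidence} is a pair $(e,v)$ with $v\in e\in H$. For $A\subseteq H$, let $V(A)$ be the union of its hyperedges, let the \emph{size} $\sz A$ be its number of incidences, and let $\partial_H(A)=V(A)\cap V(H\setminus A)$. We call $H$ \emph{$\psi$-expanding} if $|\partial_H(A)|\ge\psi\min(\sz A,\sz{H\setminus A})$ for all $A\subseteq H$. Two vertices are adjacent if they share a hyperedge; this defines connected vertex sets and components.

\paragraph{Minor-free graphs.} We use the following facts about $K_h$-minor-free graphs, for fixed $h$.
\begin{enumerate}[(M1)]
\item They have bounded degeneracy. In particular $m=\Oh(n)$, and adjacency can be tested in constant time after linear preprocessing.
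\item For every vertex set $S$, there are $\Oh(|S|+1)$ distinct sets $N(v)\cap S$~\cite{Gajarsky}.
\item For $\rho$ larger than a constant, the edges of such a graph with $\nu$ vertices can be partitioned in time $\Oh(\nu\log\nu)$ into parts with at most $\rho$ vertices each, so that the numbers of vertices of the parts sum to $\nu+\Oh(\nu\rho^{-1/3})$. This is Frederickson's recursion~\cite{Frederickson} run with the linear time separators of size $\Oh(\nu^{2/3})$ of Reed and Wood~\cite{RW}.
\end{enumerate}

\paragraph{Flows and expanders.} We use three deterministic algorithms.
\begin{enumerate}[(E1)]
\item An integral maximum flow and a minimum cut in a network with $m$ arcs and polynomially bounded integer capacities can be found in time $m^{1+o(1)}$~\cite{Flow}.
\item In the \emph{cut-matching game}, we start with an edgeless multigraph on $N\ge2$ vertices. In each round we choose disjoint sets $I_1,I_2$ with $|I_1|\le|I_2|$, and an adversary adds a matching of all of $I_1$ into $I_2$. There is a strategy, computable in time $N^{1+o(1)}$, that reaches conductance $N^{-o(1)}$ in $\Oh(\log N)$ rounds~\cite{CGLNPS}.
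\item Let a multigraph with $m$ edges and conductance $\psi$ undergo $d\le\psi m/10$ online edge deletions. In total time $\Oh(d\psi^{-2}\log m)$ one can maintain a growing set of \emph{pruned} vertices, of volume $\Oh(d/\psi)$, such that the other vertices induce a graph of conductance $\Omega(\psi)$~\cite{SW}.
\end{enumerate}

\paragraph{A potential function.}
\begin{lemma}\label{lem:g}
For every $a\ge1$ there is an increasing convex Lipschitz function $g$ on $[0,\infty)$ with $g(0)=0$ such that $g(x)+g(y)\le g(w)-1$ whenever $0\le x,y\le w-1$ and $x+y\le w+a$.
\end{lemma}
\begin{proof}
Let $g(w)=3^w-1$ for $w\le a+2$, and continue along the tangent. For $w\le a+2$ the inequality is immediate. For larger $w$, convexity gives $g(x)+g(y)\le g(w-1)+g(a+1)$ and $g(w)-g(w-1)\ge g(a+2)-g(a+1)\ge g(a+1)+1$.
\end{proof}
We fix this function for $a=2k^2$. Note that also $g(x)+g(y)\le g(x+y)$.

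\section{Reduction to graphs with a division}\label{sec:division}

For an integer parameter $q\ge1$, let $r_j=2^{(q+j)^2}$ for $j=0,1,2,\dots$

\begin{definition}
A \emph{$(q,\beta)$-division} of $G$ consists of sets $V(G)=X_0\supseteq X_1\supseteq\cdots$ of \emph{boundary vertices}, and of ever coarser partitions $\Rr_0,\Rr_1,\dots$ of $E(G)$ into \emph{regions}, such that for every level $j$:
\begin{itemize}
\item a vertex incident to two regions of $\Rr_j$ belongs to $X_j$;
\item an edge with both ends in $X_j$ forms a region of $\Rr_j$ by itself;
\item every region of $\Rr_j$ has at most $r_j$ vertices;
\item $b_j:=\sum_{R\in\Rr_j}|V(R)\cap X_j|$ is at most $\beta m(r_0/r_j)^{1/7}$.
\end{itemize}
It is represented by the sets $X_j$ and, for each region meeting $X_j$, a pointer to its parent region.
\end{definition}

Sections~\ref{sec:expander}--\ref{sec:time} prove the following statement.

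\begin{theorem}\label{thm:main}
For every $k$ and $0<\varepsilon\le1/20$ there is $q_0$ with the following property. Suppose that $G$ is given with a $(q,\beta)$-division, where $q\ge q_0$, and that adjacency in $G$ can be tested in time $\Oh(\log r_0)$. Then the $k$-vertex-connected components of $G$ can be computed deterministically in time $\Oh(m\,r_1^{\varepsilon})$. The hidden constant depends only on $k$, $\varepsilon$ and $\beta$.
\end{theorem}

For constant $q$ the time is linear. We build divisions of minor-free graphs by computing separators in contracted graphs, as in~\cite{HKRS,RW,TM}.

\begin{lemma}\label{lem:division}
For fixed $h$ and any sufficiently large constant $q$, a division of a $K_h$-minor-free graph with $b_j=\Oh(m\,r_j^{-1/6})$ can be computed in linear time.
\end{lemma}
\begin{proof}
Let $G_0=G$. To obtain $G_{i+1}$, take a maximal matching of $G_i$. If it covers at least a suitable small constant fraction of the vertices, contract it. Otherwise, by (M2), all but a small fraction of the unmatched vertices, and $\Oh(1)$ more, can be grouped in pairs with equal neighborhoods. Find these pairs by partition refinement and identify each of them. We merge parallel edges and keep loops, so that each edge of $G_i$ has an image in $G_{i+1}$; loops are ignored when choosing the pairs. All graphs $G_i$ are $K_h$-minor-free, and a vertex of $G_i$ represents at most $2^i$ vertices of $G$. Moreover, $G_i$ has size $\Oh(\theta^in+1)$ for a constant $\theta<1$. So we can compute $G_i$ for all $i\le\log n$ in linear time.

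Let $L\ge1$ be minimal with $r_L\ge n$, and use a single region at all levels $j\ge L$. For $j=L-1,\dots,1$, put $i=\lfloor(\log r_j)/8\rfloor$. Inductively, $\Rr_{j+1}$ is the preimage of a partition of $E(G_i)$. Refine each part by (M3) with $\rho=\lfloor r_j^{7/8}\rfloor$, and let $\Rr_j$ be the preimage of the result. Its regions have at most $2^i\rho\le r_j$ vertices. This step takes time $\Oh(|E(G_i)|\log r_{j+1})$, which sums to $\Oh(n)$ over all $j$.

Let $X_j$ consist of the vertices incident to at least two regions of $\Rr_j$, and let $x_j=\sum_{R\in\Rr_j}|V(R)|-n$. A vertex lies in no more subregions of a region than its image does. Therefore $x_j-x_{j+1}=\Oh(2^im\rho^{-1/3})=\Oh(m\,r_j^{-1/6})$, and so $b_j\le2x_j=\Oh(m\,r_j^{-1/6})$. The boundaries of all regions are found bottom-up in time $\Oh(\sum_jb_j)$. Finally, make each edge inside $X_j$ a region of level $j$ by itself. The partitions remain nested, and by (M1), $b_j$ grows by $\Oh(|X_j|)$.
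\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
By (M1), only a bounded number of values of $k$ give nontrivial subgraphs. For vertex connectivity, combine Lemma~\ref{lem:division} with Theorem~\ref{thm:main}.

For edge connectivity, form a graph $G^*$ by replacing each vertex $v$ with a clique $C_v$ on $k+1$ vertices, and each edge $uv$ with a new vertex adjacent to all of $C_u\cup C_v$. A $k$-edge-connected subgraph of $G$ becomes a $k$-connected subgraph of $G^*$. Conversely, if $F\subseteq G^*$ is $k$-connected, then the vertices $v$ for which $C_v$ meets $F$ induce a $k$-edge-connected subgraph of $G$, since an edge cut of this subgraph gives a separator of $F$. So it suffices to find the $k$-vertex-connected components of $G^*$.

The graph $G^*$ has bounded degeneracy, and the division of $G$ lifts to it. At a level $j\ge1$, the boundary is the union of the cliques $C_v$ with $v\in X_j$, and each edge of these cliques is a region. Every other edge follows the region of the vertex or edge of $G$ that gave rise to it. Regions and the numbers $b_j$ grow by constant factors, so this is a $(q+1,\Oh(1))$-division for large $q$.
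\end{proof}

\section{Finding sparse separations}\label{sec:expander}

The following lemma adapts to hypergraphs the usual way of maintaining expanders in nested batches~\cite{NSW,HKPW}, with the fake edges of~\cite{CGLNPS}.

\begin{lemma}\label{lem:engine}
Fix $\delta>0$, let $s$ be sufficiently large, and let $2^{-\sqrt{\log s}}\le\varphi\le1$. There is a deterministic data structure maintaining an initially empty hypergraph $H$ of size at most $s$ under insertions and deletions of incidences. On a query, it either certifies that $H$ is $s^{-\delta}$-expanding, or returns a \emph{sparse set}: a nonempty $A\subseteq H$ with $\sz A\le\sz H/2$ and $|\partial_H(A)|\le\varphi\sz A$. A returned set must be deleted before the next query. Each operation takes amortized time $\Oh(s^\delta)$.
\end{lemma}
\begin{proof}
\emph{A static procedure.} Let $K\ge0$ be an integer. Play the game (E2) on the set of incidences of $H$. To answer a pair $I_1,I_2$, compute a maximum flow in the incidence graph of $H$, where vertices have capacity $\lceil1/\varphi\rceil$ and hyperedges have unbounded capacity. Each incidence of $I_1$ supplies one unit at its hyperedge, and each incidence of $I_2$ can absorb one unit at its hyperedge.

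Suppose that the value is less than $|I_1|-K$, and let $A$ be the set of hyperedges on the source side of a minimum cut. Writing $I\cap A$ for the incidences of $I$ that belong to hyperedges of $A$, we have
\[|I_1\setminus A|+|I_2\cap A|+|\partial_H(A)|/\varphi<|I_1|-K.\]
Hence both $|I_1\cap A|$ and $|I_2\setminus A|$ exceed $K+|\partial_H(A)|/\varphi$. The smaller of $A$ and $H\setminus A$ is then a sparse set of size greater than $K$, and we stop. Otherwise, decompose the flow into paths and complete the resulting matching with at most $K$ \emph{fake} edges.

If the game ends, we get a graph $W$ of degree $\Oh(\log s)$ and conductance $s^{-o(1)}$. All but $\Oh(K\log s)$ of its edges correspond to paths, and each vertex of $H$ lies on $s^{o(1)}$ of these paths. The procedure takes time $\sz H s^{o(1)}$.

\emph{Pruning.} Delete the fake edges from $W$. Whenever an incidence $(e,v)$ is later deleted from $H$, delete from $W$ its edges and all edges whose paths use $v$. Feed these deletions to (E3). Call an incidence of $H$ \emph{good} if it is an unpruned vertex of $W$; inserted incidences are not good. There is $\gamma=s^{o(1)}$, $\gamma\ge1$, such that if $\gamma K\le\sz H$, then during the next $K$ updates:
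\begin{enumerate}[(a)]
\item at most $\gamma K$ incidences are pruned;
\item for every $A\subseteq H$, one of $A$ and $H\setminus A$ has at most $\gamma|\partial_H(A)|$ good incidences.
\end{enumerate}
Property (b) holds because the path of each remaining edge of $W$ between the two sides meets $\partial_H(A)$.

\emph{The recursion.} Let $z=\lceil s^{\delta/2}\rceil$. We define structures $\mathcal D_i$ that handle hypergraphs of size at most $z^i$, certify expansion $\psi_i$, and take amortized time $c_i$. On every query, $\mathcal D_1$ runs the static procedure with $K=0$. Thus $\psi_1=1/\gamma$ and $c_1=zs^{o(1)}$.

For $i\ge2$, put $s'=z^{i-1}$ and $K=\lfloor s'/(30\gamma)\rfloor$. The structure $\mathcal D_i$ has two modes. In the direct mode, in which it starts, it stores $H$ in $\mathcal D_{i-1}$. This mode ends when the size exceeds $s'$. The other mode is a \emph{phase}, which ends after $K$ updates. If no mode is running at a query, we enter the direct mode provided that $\sz H\le s'/2$. Otherwise we run the static procedure, and either return its sparse set or start a phase.

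During a phase, a hyperedge becomes permanently \emph{loose} as soon as fewer than half of its incidences are good. By (a), the loose hyperedges have total size at most $2(\gamma K+K)+K\le s'/6$. We store in $\mathcal D_{i-1}$ a hypergraph $H'$ consisting of the loose hyperedges and one \emph{core} hyperedge. The core contains $\lceil s'/2\rceil$ dummy vertices, and all vertices that lie both in a loose and in a non-loose hyperedge. Maintaining $H'$ takes $\Oh(s')$ updates per phase. Queries are forwarded to $H'$.

The core has more than half of the size of $H'$. So a sparse set $A$ of $H'$ consists of loose hyperedges. We have $\partial_H(A)=\partial_{H'}(A)$ and $\sz A\le s'/6\le\sz H/2$, so $A$ is sparse in $H$.

Suppose instead that $H'$ is $\psi_{i-1}$-expanding. Consider a bipartition of $H$ with $\lambda$ shared vertices, and let $A$ be the side given by (b). Its non-loose hyperedges have size at most $2\gamma\lambda$. Hence its loose hyperedges share at most $3\gamma\lambda$ vertices with the rest of $H'$, and have size at most $3\gamma\lambda/\psi_{i-1}$. So we may take $\psi_i=\psi_{i-1}/(5\gamma)$.

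Each change of mode and each run of the static procedure can be charged to $K$ preceding updates. This gives $c_i\le zs^{o(1)}+\Oh(\gamma)c_{i-1}$. For $i=\lceil2/\delta\rceil$ we obtain $c_i=s^{\delta/2+o(1)}$ and $\psi_i=s^{-o(1)}$.
\end{proof}

\section{The splitting algorithm}\label{sec:algorithm}

We now start the proof of Theorem~\ref{thm:main}. At level $j\ge1$ we use the parameters $\varphi_j=2^{-(q+j)}$ and $t_j=\lceil r_j^{\eta}\rceil$, where $\eta>0$ is a small constant depending on $k$ and $\varepsilon$. We take $q_0$ large enough that $t_j\ge\max(1/\varphi_j,3k^3)$. When the level is clear, we write $t$ for $t_j$.

\subsection{The state}

The algorithm modifies a graph $\Gamma$, initially equal to $G$. It is always a disjoint union of \emph{candidates}, each of which is a copy of an induced subgraph of $G$; isolated vertices are discarded. At each level, every edge of $\Gamma$ is assigned to a region, and some vertices of $\Gamma$ are boundary vertices. The nesting of the levels and the first three conditions in the definition of a division will hold within every candidate.

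We keep hypergraphs $H_1,H_2,\dots$, where $H_1$ is the family of edges of $\Gamma$. Each $H_j$ is partitioned into \emph{pieces}. A vertex of $H_j$ is a \emph{terminal} if it is a boundary vertex at level $j$ or lies in at least two pieces. Let $T(P)$ be the set of terminals in a piece $P$. Then $H_{j+1}$ has a hyperedge $T(P)$ for each piece $P$ of $H_j$ with $T(P)\ne\emptyset$.

In this way, each hyperedge and each piece \emph{represents} a set of edges of $\Gamma$. The edges represented by a piece of level $j$ will always lie in one candidate and in one region of level $j$. Initially, two hyperedges of $H_j$ are in the same piece exactly when they are in the same region, so $\sz{H_j}=b_{j-1}$. Induction on $j$ gives the following.
\begin{itemize}
\item[$(*)$] If one edge of $\Gamma$ at a vertex $v$ is represented in $H_j$, then all edges at $v$ are. If they are represented by at least two hyperedges, then $v$ is a vertex of $H_j$. A vertex of $H_j$ belongs to every hyperedge representing one of its edges.
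\end{itemize}

A piece is \emph{closed} if it has no terminals, and \emph{dormant} if it is closed and has size at most $2kt$.

\subsection{The rules}

The first two rules \emph{split} a piece $P$ of level $j$ into pieces $A$ and $P\setminus A$. In $H_{j+1}$, the resulting hyperedges replace $T(P)$ inside its piece. If $P$ was closed, they form a new piece, provided that they are nonempty. No terminals arise at higher levels.

\paragraph{Rule 1.} Each piece $P$ is stored in the data structure of Lemma~\ref{lem:engine}, with $s=2r_j^2$, $\varphi=\varphi_j$, and $\delta=\eta/3$. If $P$ is not dormant and a query returns a sparse set $A$, split $P$.

\medskip
Within a candidate, a region has at most $r_j^2/2$ edges, so the size bound $s$ is valid. For large $q_0$ we have $s^{\delta}\le t/k$. So once Rule~1 is exhausted, every non-dormant piece is $(k/t)$-expanding. In particular it is connected, and $|\partial_P(A)|<k$ implies that $A$ or $P\setminus A$ has size less than $t$.

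Give weight $k$ to boundary vertices and weight $1$ to all other terminals. For $A\subseteq P$, let $Z=\partial_P(A)$, and let $Z^\circ$ be the set of non-terminal vertices of $Z$ that lie in at most $t$ hyperedges. Call $A$ \emph{heavy} if $\sz A\ge t$, or if the terminals in $V(A)\setminus Z$ have total weight greater than $|Z^\circ|$.

\paragraph{Rule 2.} If $P$ is not dormant, $|\partial_P(A)|<k$, and both $A$ and $P\setminus A$ are heavy, split $P$.

\paragraph{Rule 3.} Let $A\subseteq H_j$ and $Z\subsetneq V(A)$ with $|Z|<k$ satisfy one of the following conditions.
\begin{enumerate}[(a)]
\item $A$ is a piece and $Z=T(A)$.
\item $Y=V(A)\setminus Z$ is a connected set of non-boundary vertices, $A$ consists of all hyperedges meeting $Y$, and either $\sz A\le kt$ or $A$ lies in a dormant piece.
\end{enumerate}
Suppose also that the pair is \emph{proper}: $Z$ contains a boundary vertex, or some hyperedge meets $Z$ and is not contained in $V(A)$. Then \emph{detach} $A$.

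\medskip
Let $E_A$ be the set of edges represented by $A$. It lies in one candidate and in one region $R$ of level $j$. By $(*)$, it shares only vertices of $Z$ with the other edges of $\Gamma$. Detaching $A$ is a single operation with three steps.
\begin{enumerate}
\item Duplicate each edge $e$ of $\Gamma$ with both ends in $Z$. The duplicate is in the same regions as $e$, and it forms a piece by itself at each level below $j$. If $e\notin E_A$, the duplicate joins $A$ and is reassigned to $R$ and the ancestors of $R$. If $e\in E_A$, the duplicate stays outside $A$, in the piece of level $j$ that represented $e$.
\item Remove the hyperedges of $A$ from their pieces and make them one piece of level $j$.
\item In all edges now represented by $A$, replace the vertices of $Z$ with new copies. These edges form a new candidate. The copies inherit their boundary status below level $j$, and they are non-boundary from level $j$ on.
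\end{enumerate}
The new piece is closed. So above level $j$, hyperedges only lose vertices or disappear. Below level $j$, each piece goes entirely to one of the two candidates.

The algorithm repeatedly applies a rule at the lowest level at which one applies, giving priority to Rule~1. When no rule applies, it outputs the components of $\Gamma$ with more than $k$ vertices. Termination follows from Lemma~\ref{lem:total} below.

\subsection{Correctness analysis}

\begin{lemma}\label{lem:small}
Suppose that no rule applies below level $j$. Let $e\in H_j$ have fewer than $k$ vertices, and let its component contain a vertex outside $e$. Then every edge represented by $e$ has both ends in $e$. Consequently, a set of fewer than $k$ vertices contains at most $k^2$ such hyperedges.
\end{lemma}
\begin{proof}
This is trivial for $j=1$. For $j>1$, let $e=T(P)$. Some hyperedge $T(P')$ meets $e$ and is not contained in $e$. As $P'$ is connected, one of its hyperedges meets $T(P)$ and is not contained in $V(P)$. So the pair $(P,T(P))$ is proper. Rule~3(a) does not apply, so $V(P)=T(P)$. Now apply induction to the hyperedges of $P$. The last claim holds because $\Gamma$ is simple.
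\end{proof}

A \emph{cut} of $H_j$ is a pair $(U,U')$ of sets whose union is the vertex set of a component $K$ of $H_j$, such that each hyperedge of $K$ is contained in $U$ or in $U'$, $|U\cap U'|<k$, and both $U\setminus U'$ and $U'\setminus U$ are nonempty.

\begin{lemma}\label{lem:lift}
If no rule applies and $H_j$ has a cut, then $H_{j+1}$ has a cut.
\end{lemma}
\begin{proof}
Let $(U,U')$ be a cut of a component $K$. No hyperedge contains all of $K$, so Lemma~\ref{lem:small} covers all hyperedges of $K$. Also, as $K$ is connected, every pair satisfying condition (a) or (b) of Rule~3 with $V(A)\subsetneq V(K)$ is proper.

Let $Y$ be a maximal connected subset of $U\setminus U'$, and let $A_Y$ be the set of hyperedges meeting $Y$. Then $Z_Y=V(A_Y)\setminus Y$ is contained in $U\cap U'$. A dormant piece meeting $K$ would contain $K$, and Rule~3(b) would apply to $A_Y$. So all pieces meeting $K$ are non-dormant, hence connected, and $K$ is their union.

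\emph{Claim.} At least one of the following holds:
\begin{enumerate}[(i)]
\item $Y$ contains a boundary vertex;
\item $V(A_Y)$ contains at least $k$ terminals;
\item $\sz{A_Y\cap P}\ge t$ for some piece $P$.
\end{enumerate}
Suppose not. Call a piece \emph{special} if it contains a non-terminal vertex of $Z_Y$. There are at most $k-1$ special pieces. Suppose that another piece $P$ contains a non-terminal $y\in Y$, and let $Y_0$ be the maximal connected set of non-terminals containing $y$. All hyperedges meeting $Y_0$ lie in $P$, and $Y_0\subseteq Y$ because $P$ is not special. So these hyperedges have total size less than $t$, and their vertices outside $Y_0$ are among the fewer than $k$ terminals of $V(A_Y)$. Then Rule~3(b) applies to $Y_0$, a contradiction. Thus each hyperedge of $A_Y$ outside the special pieces consists of terminals. By Lemma~\ref{lem:small}, $\sz{A_Y}\le(k-1)t+k^3\le kt$. So Rule~3(b) applies to $Y$, which proves the claim. The same claim holds for a maximal connected subset $Y'$ of $U'\setminus U$.

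\emph{Uncrossing.} Call a hyperedge of $K$ \emph{left} if it is contained in $U$, and \emph{right} otherwise. We process, one by one, the pieces $P$ whose left part $A$ and right part $P\setminus A$ are both nonempty. We have $Z=\partial_P(A)\subseteq U\cap U'$. Since Rule~2 does not apply, one of the two parts is not heavy. Say that it is $A$; the other case is symmetric. Declare all hyperedges of $P$ right, add $V(P)$ to $U'$, and remove the non-terminal vertices of $P$ from $U$.

Left hyperedges are still contained in $U$, and right ones in $U'$. The set $U\cap U'$ loses $Z^\circ$ and gains only terminals of $V(A)\setminus Z$. These have total weight at most $|Z^\circ|<k$. So $|U\cap U'|$ does not grow, and no boundary vertex enters $U\cap U'$. Moreover, no terminal ever leaves $U$ or $U'$. At the end, every piece is entirely left or entirely right.

\emph{Both sides survive.} We show that now $U\setminus U'$ contains a terminal. In case (i), the boundary vertex is one. In case (ii), $U$ contains $k$ terminals, and not all of them are in $U'$. In case (iii), the left part of $P$ was heavy, so $P$ ends up left. It suffices to show that $|T(P)|\ge k$.

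Suppose that $|T(P)|<k$. By Lemma~\ref{lem:small}, the hyperedges inside $T(P)$ have total size at most $k^3<t$. Hence $V(P)\ne T(P)$. Next, $K$ has a vertex outside $V(P)$, as the claim for $Y'$ shows. In case (i) for $Y'$, the boundary vertex stays outside $U\supseteq V(P)$. In case (ii), one of the $k$ terminals is not in $P$. In case (iii), the corresponding piece differs from $P$ because $P$ is expanding, and it is too large to lie inside $T(P)$. So Rule~3(a) applies to $P$, a contradiction.

By symmetry, $U'\setminus U$ contains a terminal as well. The terminals of $K$ form a component of $H_{j+1}$, and $(U,U')$ restricted to them is a cut.
\end{proof}

\begin{lemma}\label{lem:correct}
When no rule applies, the components of $\Gamma$ with more than $k$ vertices are copies of the $k$-vertex-connected components of $G$, one for each.
\end{lemma}
\begin{proof}
Detaching replaces a candidate with the two sides of a separation of order less than $k$. By step~1, both sides are induced subgraphs. So throughout the algorithm, every $k$-connected subgraph of $G$ lies in some candidate, and two candidates share fewer than $k$ vertices of $G$.

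The hypergraph $H_j$ is empty for large $j$, so by Lemma~\ref{lem:lift}, $H_1$ has no cut. Thus each component of $\Gamma$ with more than $k$ vertices is $k$-connected. Every $k$-connected subgraph of $G$ lies in one of these components, and no two of them share $k$ vertices of $G$. The lemma follows.
\end{proof}

\section{Time analysis}\label{sec:time}

\subsection{Counting the changes}

Consider any moment of the execution. Let $D_j$ be the number of applications of Rule~3 at level $j$ so far, and define $D_{\ge j}$ and $D_{>j}$ by summation. Let $\Lambda_j$ be the sum of $|\partial_P(A)|$ over all splits at level $j$, and put $Q_j=b_j+\Lambda_j$ and $Q_0=b_0=2m$. Let $N_j$ be the number of incidences \emph{created} in $H_j$, including the initial ones. An incidence that only passes to another hyperedge, another piece, or a copy of its vertex is not counted again.

A split at level $j-1$ creates at most $2|\partial_P(A)|$ incidences in $H_j$, and a detachment at level $j$ or above creates at most $k^2$. With constants depending only on $k$, this gives
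\begin{equation}\label{eq:N}
N_j=\Oh(Q_{j-1}+D_{\ge j}).
\end{equation}

\begin{lemma}\label{lem:D}
$D_j=\Oh(Q_{j-1}+D_{>j})$.
\end{lemma}
\begin{proof}
For a component of $H_j$, let $w$ be its number of vertices, with boundary vertices counted twice. Take the sum of $g(w)$ over all components as the potential. Components never merge, so the potential can grow only when vertices are created, by $\Oh(1)$ per vertex. Apart from the copies made by Rule~3 at level $j$, only $\Oh(Q_{j-1}+D_{>j})$ vertices are ever created in $H_j$.

Now apply Rule~3 at level $j$ inside a component with value $w$. The detached part has value at most $|V(A)|$, which is at most $w-1$ because the pair is proper. The rest has value at most $w-1$, because it loses $V(A)\setminus Z$. The two values sum to at most $w+k$. By Lemma~\ref{lem:g}, the potential drops by at least one.
\end{proof}

\begin{lemma}\label{lem:rule1}
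The sets split off by Rule~1 at level $j$ have total size $\Oh(N_j\log r_j)$.
\end{lemma}
\begin{proof}
Give a piece of size $x$ the potential $x\log x$ if it is not closed, and $\min(x,(3x-4kt)^+)\log x$ if it is. Both functions are superadditive, and they agree for $x\ge2kt$. Creating an incidence adds $\Oh(\log r_j)$. Deleting incidences, losing terminals, and Rule~2 do not increase the potential.

Nor does Rule~3, once its duplicates have been paid for. Indeed, either $A$ lies in one piece and superadditivity applies, or the new closed piece has size at most $kt+k^2\le4kt/3$ and potential zero. Finally, Rule~1 acts on a piece with potential $x\log x$ and has $\sz A\le x/2$. So it decreases the potential by at least $\sz A$.
\end{proof}

\begin{lemma}\label{lem:Q}
Rule~2 is applied $\Oh(b_j+\varphi_jN_j\log r_j)$ times at level $j$, and $Q_j=\Oh(b_j+\varphi_jN_j\log r_j)$.
\end{lemma}
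\begin{proof}
Extend the weights of terminals by giving weight $\min(1,d/t)$ to a non-terminal lying in $d$ hyperedges. Let $w(P)$ be the total weight of $V(P)$ plus $k\sz P/t$, and put $F=g(6k^2)$. Define
\[\Phi(P)=\begin{cases}0&\text{if $P$ represents a single edge,}\\ (g(w(P))-F)^+&\text{otherwise, if $P$ is closed,}\\ g(w(P))&\text{otherwise.}\end{cases}\]
A piece representing a single edge is never split and never comes to represent more edges. This covers the pieces created at level $j$ by detachments at higher levels. Copying vertices in such a detachment increases no weight. The initial terminals contribute $\Oh(b_j)$ to the total potential. Every other created incidence involves no new terminal of its piece, so it adds $\Oh(1/t)$. This is $\Oh(\varphi_jN_j)$ in total. It remains to examine the rules at level $j$.

\emph{Rule 1.} Let $\lambda=|\partial_P(A)|$. The values $w$ of the two parts sum to at most $w(P)+2k\lambda$. If $\lambda=0$ and $P$ is closed, then so are both parts. Hence the potential grows by $\Oh(\lambda)$. By Lemma~\ref{lem:rule1}, the numbers $\lambda$ sum to $\Oh(\varphi_jN_j\log r_j)$.

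\emph{Rule 3.} Apart from the cost of the duplicates, the potential does not grow. In case (b), the old pieces only lose hyperedges. The new piece is closed and has size at most $(2k+1)t$, so its value $w$ is at most $6k^2$ and its potential is zero. In case (a), let $w$ be the value of the piece with all duplicates added. The new piece has potential at most $(g(w)-F)^+$. What remains of the old piece consists of edges inside $Z$, so its potential is at most $\min(g(w),F)$. The sum is $g(w)$.

\emph{Rule 2.} One part has size less than $t$ and is heavy, so $P$ is not closed. Only the vertices of $Z^\circ$ gain weight, at most one each. Since $A$ is heavy, removing it takes away at least $|Z^\circ|+1$ from $w(P)$, either through its terminals or through the term $k\sz A/t\ge k$. So $w(P\setminus A)\le w(P)-1$ after the split, and symmetrically $w(A)\le w(P)-1$. The two values sum to at most $w(P)+2k^2$. By Lemma~\ref{lem:g}, the potential drops by at least one.

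This bounds the number of applications of Rule~2. Each of them adds less than $k$ to $\Lambda_j$.
\end{proof}

\begin{lemma}\label{lem:total}
Let $m_j=m(r_0/r_j)^{1/7}$. If $q_0$ is large enough, then $Q_j=\Oh(m_j)$ and $N_j+D_{\ge j}=\Oh(m_{j-1})$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Let $c\ge1$ bound the constants in \eqref{eq:N} and in Lemmas~\ref{lem:D} and~\ref{lem:Q}. Only finitely many $Q_j$ are nonzero at the considered moment, so $M=\max_jQ_j/m_j$ is finite. We have $m_{j-1}/m_j=2^{(2(q+j)-1)/7}\ge2(c+1)$. Lemma~\ref{lem:D} gives $D_{\ge j}\le cQ_{j-1}+(c+1)D_{\ge j+1}$, and therefore
\[D_{\ge j}\le cM\sum_{i\ge0}(c+1)^im_{j-1+i}\le2cMm_{j-1}.\]
By \eqref{eq:N}, $N_j\le3c^2Mm_{j-1}$. Now Lemma~\ref{lem:Q} yields
\[\frac{Q_j}{m_j}\le c\beta+3c^3\,(q+j)^2\,2^{-(q+j)}\,2^{2(q+j)/7}\,M\le c\beta+M/2.\]
As $Q_0/m_0=2$, we conclude that $M\le\max(2,2c\beta)$.
\end{proof}

In particular, only $\Oh(\log m)$ levels are ever nonempty, and the algorithm terminates.

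\subsection{Implementation}

We cannot afford to rename a vertex in all edges that move to a new candidate. Instead, vertices have names that are local to regions.

\paragraph{Ports.} At level $j$, the incidences of a vertex within one piece form an \emph{attachment}, and its attachments within one region form a \emph{port}. We keep these as doubly linked lists with their sizes. A port also stores its boundary flag and the corresponding vertex of $G$. A piece stores its size, its number of vertices, and the list and total weight of its terminals.

A non-boundary vertex has a single port. So a vertex is a terminal exactly when its port is flagged or has at least two attachments. The attachments of terminals at level $j$ are the incidences of $H_{j+1}$, and we link them accordingly. This arranges the ports of each vertex of $\Gamma$ in a tree, from which we recover $\Gamma$ at the end. Each port keeps two search trees. The first holds its child ports, keyed by region. The second holds its hyperedges that come from single-edge regions of the level below, keyed by the other end in $G$.

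\paragraph{Splits.} We move the hyperedges of $A$ to a new piece explicitly. In $H_{j+1}$, the part with more terminals keeps the old hyperedge, and the incidences of the other part are moved.

\paragraph{Duplicating edges.} Candidates are induced subgraphs, so the edges inside $Z$ are found by adjacency tests in $G$. Let $e=uv$ be one of them. If both ends are boundary vertices at level $j$, then $e\notin E_A$, and the duplicate gets new ports at all lower levels.

Otherwise $e$ lies in the current region, and we locate it by descending from the ports of $u$ and $v$. Suppose that we are at level $i$. If both ends are boundary vertices at level $i-1$, which is always the case for $i=1$, then $e$ is a hyperedge of $H_i$ and is found in the second search tree. Otherwise one end has a single child port, and its region contains $e$. The child port of the other end in this region is unique or is found in the first search tree. The descent gives the ports and the pieces of $e$ at all levels up to $j$.

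\paragraph{Copying vertices.} In case (a) of Rule~3, $A$ keeps its piece and its data structure. In case (b), we move its hyperedges explicitly. Then, for each $z\in Z$, we divide the port of $z$ by moving the attachment of $A$ to a new port.

Whenever a port is divided, we scan the incidences of the smaller of the two resulting ports; the larger one inherits the search trees. The scan finds all child ports with attachments on both sides, and we divide those recursively. The other child ports need no change. The data structures of Lemma~\ref{lem:engine} use attachments as their vertices, so they are not affected by dividing ports.

\paragraph{Elementary changes.} Neither hyperedges nor ports are ever merged. So the usual smaller-half argument shows that $\Oh(N_j\log r_j)$ incidences of level $j$ are moved or scanned when they are divided. Rule~1 moves as many, by Lemma~\ref{lem:rule1}. Each application of Rule~2 or Rule~3 moves $\Oh(t_j)$ further incidences, where in Rule~2 we move the smaller side. An attachment changes its terminal status only when an incidence of $H_{j+1}$ is created or deleted. By Lemmas~\ref{lem:Q} and~\ref{lem:total}, level $j$ undergoes $\Oh(m_{j-1}t_j\log r_j)$ elementary changes. Each takes amortized time $t_j^{\Oh(1)}$.

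\subsection{Finding applicable rules}

Rules~1 and~3(a) are tested for a piece whenever it has changed. For the other rules we use local search. Whenever a hyperedge, attachment, port or piece of size at most $3kt$ is created or changed, including a change of its terminals, we \emph{mark} all its hyperedges. This makes $\Oh(t)$ marks per elementary change. Once the lower levels and Rule~1 are exhausted, we search from a marked hyperedge for a set $A$ containing it, and we remove the mark if there is none.

\paragraph{Rule 3(b).} Guess a vertex of $Y$ in the marked hyperedge and run a graph search from it. At each new vertex, guess whether it belongs to $Z$, and continue through it only if it does not. The search has $\Oh(kt)$ steps and fewer than $k$ positive guesses. So all possibilities can be enumerated in time $t^{\Oh(k)}$.

Condition (b) depends only on the hyperedges of $A$, on the ports of $Y$, and on whether the piece is dormant. So a hyperedge of $A$ is marked when the condition becomes true.

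\paragraph{Properness.} If $Z$ has no boundary vertex, then all hyperedges meeting $Z$ are listed in its ports. By Lemma~\ref{lem:small}, at most $k^2$ of them lie inside $Z$. So it suffices to inspect $k^2+1$ hyperedges outside $A$ at each vertex of $Z$. If the pair is not proper, these hyperedges represent only edges inside $Z$, and they cannot acquire other vertices. So the pair cannot become proper while $A$ and $Z$ stay the same.

\paragraph{Rule 2.} Suppose that the rule applies, and let $A$ be inclusion-minimal among the sets of size less than $t$ to which it applies. Divide $A$ into \emph{blocks}: maximal sets of hyperedges connected through vertices outside $Z=\partial_P(A)$. If $A'\subsetneq A$ is a union of blocks, then $\partial_P(A')\subseteq Z$ and $P\setminus A'$ is heavy. By minimality, $A'$ is not heavy. It follows that $A$ has at most $k$ blocks. It also follows that the blocks cannot be put in two nonempty groups sharing no vertex of $Z^\circ$, as one of the groups would be heavy.

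We enumerate all sets of size less than $t$ with these two properties that contain the marked hyperedge. We search as above, and whenever a block is finished, we guess whether to continue from one of the at most $kt$ hyperedges at the vertices of $Z^\circ$ found so far. There are $t^{\Oh(k)}$ outcomes, and each is checked using the stored sizes and weights.

Whether such a set $A$ is heavy depends only on its hyperedges and on their attachments, and an attachment of size greater than $t$ always corresponds to a vertex of $Z\setminus Z^\circ$. The set $P\setminus A$ is heavy whenever $\sz P\ge2t$. So a hyperedge of $A$ is marked when the rule becomes applicable to it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The output is correct by Lemma~\ref{lem:correct}. The time spent on level $j$ is $m_{j-1}t_j^{\Oh(k)}$, which is $\Oh(m_{j-1}r_j^{\varepsilon})$ if $\eta$ is small enough. Since $r_j/r_1\le(r_{j-1}/r_0)^2$ and $\varepsilon\le1/20$, the total time is
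\[\Oh\Bigl(m\,r_1^{\varepsilon}\sum_{j\ge1}(r_0/r_{j-1})^{1/7-1/10}\Bigr)=\Oh(m\,r_1^{\varepsilon}).\qedhere\]
\end{proof}

\section{Non-sparse graphs}\label{sec:dense}

Every graph has a trivial division with $q=\max(q_0,\lceil\sqrt{\log n}\,\rceil)$: at each level $j\ge1$, take one region and no boundary vertices. Then $r_1=n^{1+o(1)}$, and binary search is a fast enough adjacency test. So Theorem~\ref{thm:main} handles any graph in time $\Oh(mn^{\varepsilon})$, for every fixed $\varepsilon>0$. To make the dependence on $m$ linear, we first cover most of the edges by the components of a random subgraph.

\begin{lemma}\label{lem:common}
The $k$-vertex-connected components of an $n$-vertex graph have $\Oh(kn)$ vertices in total. Given them and $m$ pairs of vertices, one can find in time $\Oh(m+n)$, for each pair, a component containing both vertices if there is one.
\end{lemma}
\begin{proof}
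We claim that any $\ell\ge1$ components $C_1,\dots,C_\ell$ and any vertex set $U$ satisfy $\sum_i|C_i\cap U|\le|U|+(k-1)(\ell-1)$. For $\ell\ge2$, the union of the components is not $k$-connected, so it has a separation of order less than $k$. Each $C_i$ lies on one side and both sides are used, so induction applies.

Since $|C_i|>k$, the claim gives $\ell\le n/2$ and the bound on the total size. It also shows that the incidence graph of vertices and components is $2k$-degenerate. Orient this graph with out-degrees at most $2k$. If $u,v\in C$, then $C$ is an out-neighbor of $u$ or of $v$, or both $u$ and $v$ are out-neighbors of $C$. The first case is checked in constant time. The second concerns $\Oh(n)$ pairs, which we match with the given pairs by radix sort.
\end{proof}

Let $S$ contain each edge of $G$ independently with probability $p$. Call the vertex sets of the $k$-vertex-connected components of $S$ \emph{clusters}. Call an edge of $G$ \emph{uncovered} if no cluster contains both of its ends.

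\begin{lemma}\label{lem:sample}
The expected number of uncovered edges is at most $2kn/p$.
\end{lemma}
\begin{proof}
Reveal the sample edge by edge. Call an edge \emph{new} if its ends do not lie in a common $k$-connected subgraph of the edges sampled before it. Every uncovered edge is new. The sampled new edges contain no $(k+1)$-connected subgraph, because the last edge of such a subgraph would not be new. By Mader's theorem~\cite{Mader}, average degree $4k$ forces a $(k+1)$-connected subgraph. So at most $2kn$ new edges are sampled. Each new edge is sampled with probability $p$, independently of the past.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Take $p=n^{-\varepsilon/2}$, and compute the clusters in expected time $\Oh(m+pm\cdot n^{\varepsilon/2})=\Oh(m)$. Using Lemma~\ref{lem:common}, find the uncovered edges, and assign to every other edge a cluster containing its ends.

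Now run the algorithm of Section~\ref{sec:algorithm} with the trivial division, but let $\Gamma=H_1$ be the hypergraph consisting of the uncovered edges and the clusters. Its expected size is $\Oh(n^{1+\varepsilon/2})$. Candidates are no longer stored as induced subgraphs. Instead, we keep the following invariant: each edge of $G$ with both ends in a candidate either is present in it, or has its assigned cluster present in it.

We add one step before detaching. Each edge of $G$ inside $Z$ that is not present is inserted into $H_1$, in the piece containing its assigned cluster. This changes no terminals. The edge is then duplicated as usual. The invariant survives, since an edge that is still absent has an end outside $Z$, and its cluster goes to the same side as that end.

The analysis needs only the following remarks. The extra step creates at most $k^2$ incidences of $H_1$ per detachment, so \eqref{eq:N} still holds, and so does the rest of Section~\ref{sec:time} with $\sz{H_1}$ in place of $2m$. The proof of Lemma~\ref{lem:small} shows that every member of $H_1$ represented by $e$ is contained in $e$. Clusters have more than $k$ vertices, so these members are edges, and Lemmas~\ref{lem:small} and~\ref{lem:lift} stand.

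For Lemma~\ref{lem:correct}, observe that a candidate has the same separations of order less than $k$ as the subgraph of $G$ induced by its vertices. One direction is the invariant, and the other holds because clusters are $k$-connected. So the output is correct. Using Theorem~\ref{thm:main} with a sufficiently small exponent, this run takes expected time $\Oh(n^{1+\varepsilon})$.
\end{proof}

\section{Open problems}\label{sec:open}

The main case left open is that of sparse graphs without small separators. There, the first levels of our hierarchy cannot be confined to small regions.

\paragraph{Problem 1.} Can the maximal $4$-connected subgraphs of a graph of bounded degree be found in linear time?

\bigskip
Theorem~\ref{thm:main} does not need an excluded minor. We used that assumption to construct the division quickly.

\paragraph{Problem 2.} Can a division with constant parameters be constructed in linear time in every subgraph-closed class with strongly sublinear separators?

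\bigskip
Randomness enters only through Lemma~\ref{lem:sample}.

\paragraph{Problem 3.} Can the bound $\Oh(m+n^{1+\varepsilon})$ be achieved deterministically?

\end{document}
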